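\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\title{Griffiths--McCoy singularities and stable limit laws\\ for the randomly layered Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\tP{\widetilde{\mathbb{P}}}
\def\tE{\widetilde{\mathbb{E}}}
\def\sK{\mathsf{K}}
\def\sL{\mathsf{L}}
\def\cN{\mathcal{N}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\maketitle

\begin{abstract}
We study the McCoy--Wu model, the planar Ising model whose couplings are random but constant along each column, at every temperature of its paramagnetic Griffiths phase. For bounded couplings that obey a logarithmic non-lattice condition, we prove that the singular part of the bulk magnetization in a small field $H$ is asymptotic to an explicit non-zero multiple of $H^\gamma|\log H|^{1+\gamma}$, with one more logarithm when $\gamma$ is an odd integer. The exponent $\gamma\in(0,\infty)$ solves a moment equation and varies with the temperature. We also find the exact asymptotics of the distribution of Lee--Yang zeros near the origin and of the averaged correlation along a column. When $\gamma<1$, the susceptibility of a strip of width $n$, divided by $n^{1/\gamma}(\log n)^2$, converges to a stable law.

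The method is adapted from Hammond's proof \cite{Ham} of stable limits for randomly biased walks on trees. Rare ordered bands of columns take the place of the dead ends that trap the walk.
\end{abstract}

\tableofcontents

\subsection*{Glossary of notation}
\begin{center}
\begin{tabular}{lll}
$K_x,L_x$ & horizontal and vertical couplings & Definition \ref{def:model}\\
$M(H),\chi_I$ & mean magnetization; susceptibility of a strip & Definition \ref{def:model}\\
$X_x,S_x,\Delta(x,y)$ & increments, potential and ascents & Definition \ref{def:pot}\\
$\gamma,\tP,v,\rho_j$ & exponent, tilted law and its constants & Definition \ref{def:tilt}\\
$\tau,\tau',\mu_j$ & lifetimes and moments of a strip & Definition \ref{def:life}\\
$\Lambda$ & distribution of the Lee--Yang zeros & (\ref{eq:LY})\\
$g_{xy},G_I$ & matrix that determines the spectrum & Section \ref{sec:life}\\
$m_I^{++},m_r$ & magnetizations between plus columns & Section \ref{sec:bc}\\
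$W,\omega$ & local weight and share of a pair & Section \ref{sec:corr}\\
$\xi$ & constant in the tail of the lifetime & (\ref{eq:xi})
\end{tabular}
\end{center}

\section{Introduction}

A ferromagnet held above its critical temperature responds analytically to a weak magnetic field. Frozen impurities spoil this picture. A large sample contains rare regions whose couplings are so strong that they would be ordered on their own, and Griffiths \cite{Gri69} showed that such regions can destroy analyticity before long-range order sets in. When the impurities are arranged in lines, the effect should be much larger. McCoy \cite{McC} found, for the layered model that he had introduced with Wu \cite{MW}, that the boundary magnetization has a power-law singularity in the field, and that the boundary susceptibility is infinite on a whole interval of temperatures.

Such power laws, whose exponents move continuously with the temperature, are now called Griffiths--McCoy singularities. In this article we prove that they occur in the bulk of the McCoy--Wu model, and we determine them to leading order, with their logarithmic factors and amplitudes.

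\begin{definition}\label{def:model}
Let $\nu$ be a probability measure with compact support in $(0,\infty)^2$. Under $\P$, the pairs $(K_x,L_x)$, $x\in\Z$, are independent with law $\nu$. For an interval $I\subseteq\Z$ and $H\ge0$, let $\av{\cdot}_{I,H}$ be the Ising state on $I\times\Z$, obtained as a limit with free boundary conditions, for the weight
\[
\exp\sum_{x,t}\big(K_x\sigma_{x,t}\sigma_{x+1,t}+L_x\sigma_{x,t}\sigma_{x,t+1}+H\sigma_{x,t}\big).
\]
We omit $H$ when it is zero, and we set
\[
M(H)=\E\av{\sigma_{0,0}}_{\Z,H},\qquad \chi_I=\sum_{x,y\in I}\sum_{t\in\Z}\av{\sigma_{x,0}\sigma_{y,t}}_I .
\]
\end{definition}

\begin{definition}\label{def:pot}
Set $X_x=2L_x+\log\tanh K_x$. The potential $S$ is given by $S_0=0$ and $S_{x+1}-S_x=X_x$. A \emph{pair} is a couple of integers $x\le y$. Its \emph{ascent} is $\Delta(x,y)=X_x+\dots+X_y$.
\end{definition}

The homogeneous model with couplings $(K_0,L_0)$ is ordered exactly when $X_0>0$, and McCoy and Wu's equation for the critical point is $\E X_0=0$. The paramagnetic Griffiths phase is therefore described by the first of our two hypotheses.

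\begin{hyp}\label{hyp:phase}
$\E X_0<0$ and $\P(X_0>0)>0$.
\end{hyp}

\begin{hyp}\label{hyp:nonlat}
The law of $X_0$ is not supported on $d\Z$ for any $d>0$.
\end{hyp}

\begin{definition}\label{def:tilt}
Let $\gamma$ be the unique positive solution of
\begin{equation}\label{eq:gamma}
\E\big(e^{2L_0}\tanh K_0\big)^\gamma=\E e^{\gamma X_0}=1 .
\end{equation}
Under $\tP$, the columns are independent with the tilted law $\tilde\nu=e^{\gamma X_0}\nu$. Put $v=\tE X_0$, which is positive by convexity. Let $m^+(x)$ be the spontaneous magnetization at $(x,0)$ in the plus state on $\Z^2$, and set
\[
\rho_j=v^{-1}\,\tE\big[m^+(0)^j\big],\qquad j=1,2 .
\]
\end{definition}

The inverse temperature has been absorbed into $\nu$. As the temperature falls through the Griffiths phase towards the critical point, $\gamma$ decreases from $\infty$ to $0$.

The physical literature on this phase is large. Shankar and Murthy \cite{SM} located it for general layered disorder. Fisher \cite{Fis} predicted the bulk singularities near the critical point by a renormalization group for the closely related random transverse-field Ising chain. Equation (\ref{eq:gamma}), in which $1/\gamma$ is the dynamical exponent, was obtained for that chain in \cite{IR,IJL}, and extreme-value statistics for the spectral gap were predicted in \cite{JLI}. These derivations are not proofs. McCoy's computation concerns the boundary spin and a special narrow law of disorder. The continuum approximation behind the calculations of McCoy and Wu has been analysed by Comets, Giacomin and Greenblatt \cite{CGG}.

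Rigorous decay estimates for Ising models with lines of disorder appear in \cite{CK,AKN}, but they do not identify the exponent. Chelkak, Hongler and Mahfouf \cite{CHM} express the zero-field magnetization of a layered model through Hankel determinants, and they name the Griffiths--McCoy transition among the questions that remain to be understood. A basic obstacle is that the model is not exactly solvable in a bulk field.

A toy model shows what to expect; this picture is standard in physics \cite{TH,Voj}. A band of columns across which $S$ climbs by $s$ is internally ordered. Read along the columns, it resembles one large spin, of size $\mu$ proportional to $s$, which changes sign once in about $\tau=e^s$ rows. We call such a band a \emph{trap}. In a field, a two-state system of this kind adds
\begin{equation}\label{eq:twolevel}
E_{\tau,\mu}(H)=\sqrt{(2\tau)^{-2}+\mu^2H^2}-(2\tau)^{-1}
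\end{equation}
per row to the logarithm of the partition function. Traps with lifetime above $\tau$ have density of order $\tau^{-\gamma}$. The field polarizes those with $\tau\mu H\gtrsim1$, and so they should contribute about $H^\gamma|\log H|^{1+\gamma}$ to the magnetization. The next definition gives $\tau$ and $\mu$ an exact meaning.

\begin{definition}\label{def:life}
Let $I$ be a finite interval with at least two elements. On functions of $\sigma\in\{\pm1\}^I$, let $\sigma_x$ act by multiplication, and let $R_x$ reverse the spin at $x$. Define $L^*_x$ by $\tanh L_x^*=e^{-2L_x}$, and put $\mathcal K=\sum_{x,x+1\in I}K_x\sigma_x\sigma_{x+1}$ and $\mathcal L=\sum_{x\in I}L_x^*R_x$. The transfer matrix $T_I$ is the multiple of $e^{\mathcal K/2}e^{\mathcal L}e^{\mathcal K/2}$ whose top eigenvalue is one.

Write its next two eigenvalues as $e^{-1/\tau_I}\ge e^{-1/\tau_I'}$. We call $\tau_I$ the \emph{lifetime} of $I$. Let $\Phi_0,\Phi_1$ be real unit eigenvectors for the top two eigenvalues, and set
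\[
\psi_x=|(\Phi_1,\sigma_x\Phi_0)|,\qquad \mu_j=\sum_{x\in I}\psi_x^{\,j},\quad j=1,2 .
\]
\end{definition}

One further object is needed. By the Lee--Yang theorem \cite{LY}, the partition function of a finite box with free boundary conditions satisfies
\[
Z(H)=Z(0)\prod_j\big(1+\sinh^2H/\sin^2\theta_j\big)^{1/2},
\]
where the $i\theta_j$, with $\theta_j\in(-\pi/2,\pi/2]$, are its zeros modulo $i\pi$; there is one for each vertex. As the box grows, its averaged magnetization density tends to $M(H)$, by Griffiths' inequalities. A measure is determined by its Stieltjes transform, so the averaged empirical law of the $|\theta_j|$ converges to a probability measure $\Lambda$ on $[0,\pi/2]$, and
\begin{equation}\label{eq:LY}
M(H)=\sinh H\cosh H\int\frac{\Lambda(d\theta)}{\sinh^2H+\sin^2\theta},\qquad H>0 .
\end{equation}

We write $f\sim g$ when $f/g\to1$. Here is our main result.

\begin{theorem}\label{thm:main}
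Assume Hypotheses \ref{hyp:phase} and \ref{hyp:nonlat}. The constants $\rho_1,\rho_2$, and the constant $\xi$ given in (\ref{eq:xi}), belong to $(0,\infty)$. Put
\[
A=\frac{\xi\,(2\rho_1)^{1+\gamma}\,\Gamma(1+\gamma/2)}{2\sqrt\pi\;\Gamma\big((3+\gamma)/2\big)} .
\]
\begin{enumerate}
\item[(i)] As $\theta\downarrow0$, \ $\Lambda[0,\theta]\sim A\,\big(\theta|\log\theta|\big)^{1+\gamma}$.
\item[(ii)] There are real numbers $\chi^{(j)}$ such that, as $H\downarrow0$,
\[
M(H)-\sum_{\substack{1\le j<\gamma\\ j\ \mathrm{odd}}}\chi^{(j)}H^j\ \sim\
\begin{cases}
\dfrac{\pi(1+\gamma)A}{2\cos(\pi\gamma/2)}\,H^\gamma|\log H|^{1+\gamma}&\text{if }\gamma\notin\{1,3,5,\dots\},\\[3mm]
(-1)^{\frac{\gamma-1}2}\dfrac{(1+\gamma)A}{2+\gamma}\,H^\gamma|\log H|^{2+\gamma}&\text{if }\gamma\in\{1,3,5,\dots\}.
\end{cases}
\]
\item[(iii)] As $t\to\infty$, \ $\E\av{\sigma_{0,0}\sigma_{0,t}}_\Z\sim\xi\rho_2\,\Gamma(1+\gamma)\,t^{-\gamma}\log t$.
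\item[(iv)] For $w>0$, $\P\big(\tau_{[1,n]}\le wn^{1/\gamma}\big)\to\exp\{-\xi w^{-\gamma}\}$ as $n\to\infty$. If $\gamma<1$, then also
\[
\frac{\chi_{[1,n]}}{n^{1/\gamma}(\log n)^2}\ \longrightarrow\ 2(\rho_1/\gamma)^2\big(\xi\,\Gamma(1-\gamma)\big)^{1/\gamma}\,\mathcal S_\gamma
\]
in distribution, where $\mathcal S_\gamma$ is the stable variable with Laplace transform $y\mapsto\exp\{-y^\gamma\}$.
\end{enumerate}
\end{theorem}

In particular, the bulk susceptibility $\lim_{H\downarrow0}M(H)/H$ is infinite exactly when $\gamma\le1$, that is, when $\E(e^{2L_0}\tanh K_0)\ge1$. At no temperature of the phase is $M$ infinitely differentiable at zero.

All four statements will be deduced from a description of a single trap.

\begin{theorem}\label{thm:trap}
Assume Hypotheses \ref{hyp:phase} and \ref{hyp:nonlat}, and let $\tau,\mu_1,\mu_2$ be those of the interval $[1,N]$. As $s\to\infty$, uniformly in $s^{3/2}\le N\le s^4$,
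\begin{equation}\label{eq:tail}
\P(\tau>e^s)\sim\xi Ne^{-\gamma s},
\end{equation}
and, for $j=1,2$ and each $q>0$,
\begin{equation}\label{eq:moment}
\E\Big[\,\big|\mu_j/s-\rho_j\big|^q\ \Big|\ \tau>e^s\Big]\to0 .
\end{equation}
\end{theorem}

The rest of this introduction states the results on which Theorem \ref{thm:trap} rests and explains their origin. Section \ref{sec:trap} proves them and then proves Theorem \ref{thm:trap}. Section \ref{sec:blocks} derives Theorem \ref{thm:main}.

Both hypotheses are in force from now on. The positive constants $c,C$ depend only on $\nu$ and on parameters that have been fixed, and they may change from line to line. We use the following standard facts, for which see \cite{Grim,GHS}.
\begin{itemize}
\item Correlations increase with the couplings and with non-negative fields (Griffiths).
\item The magnetization at a site is a subadditive function of the vector of non-negative fields (a consequence of the GHS inequality).
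\item In the FK representation, correlations are connection probabilities. This representation has the domain Markov property, is monotone in the boundary condition, satisfies the FKG inequality, and has a planar dual of the same type.
\end{itemize}

\subsection{The lifetime of a strip}\label{sec:life}

Put $a_x=1/\cosh L_x^*$ and $b_x=1/\sinh K_x$, and define
\[
g_{xy}=a_x\,b_y\,e^{\Delta(x,y)}\quad\text{if }x\le y,\qquad g_{xy}=0\quad\text{if }x>y .
\]
Let $G_I$ be the matrix $(g_{xy})_{x,y\in I}$ with its last column multiplied by $\cosh K_{\max I}$. We write $\|\cdot\|$ for the Euclidean norm and the associated operator norm.

\begin{prop}\label{prop:spec}
Let $|I|=n\ge2$. The eigenvalues of $T_I$ are $\exp\{-\sum_{i\in J}\varepsilon_i\}$, $J\subseteq[1,n]$, where $0<\varepsilon_1<\dots<\varepsilon_n$ and the numbers $1/\sinh(\varepsilon_i/2)$ are the singular values of $G_I$. Moreover,
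\begin{gather}
\tau=\tfrac12\|G_I\|+O(1),\qquad c\|G_I\|\le\tau\le C\|G_I\|,\qquad \tau>\tau'\ge c,\label{eq:norm}\\
\P(\tau>e^s)+\P(\tau\tau'>e^s)\le Cn^Ce^{-\gamma s}\quad\text{for all real }s,\label{eq:crude}\\
\av{\sigma_{x,0}\sigma_{y,t}}_I\le e^{-|t|/\tau},\qquad
\big|\av{\sigma_{x,0}\sigma_{y,t}}_I-\psi_x\psi_ye^{-|t|/\tau}\big|\le e^{-|t|/\tau'} .\label{eq:spectral}
\end{gather}
\end{prop}

The product $\tau\tau'$ thus obeys the same tail bound as $\tau$. A narrow strip with a long lifetime will therefore usually have only one slow mode.

\subsection{The reach of a boundary condition}\label{sec:bc}

Let $m_I^{++}(x)$ be the zero-field magnetization at $(x,0)$ when all spins in the two columns adjacent to $I$ are fixed to be plus. Abbreviate $m_r(x)=m^{++}_{[x-r,x+r]}(x)$. This variable depends only on the couplings indexed by $[x-r-1,x+r]$.

\begin{prop}\label{prop:bc}
For $I=[1,n]$ and $x\in I$,
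\begin{equation}\label{eq:plusplus}
m_I^{++}(x)\le C\sqrt n\,\Big(\exp\big\{\min_IS-\min_{[1,x]}S\big\}+\exp\big\{\max_{[x,n]}S-\max_IS\big\}\Big).
\end{equation}
Furthermore, $\E\,m_r(0)\le Ce^{-cr}$, while $m^+(0)>0$ holds $\tP$-almost surely.
\end{prop}

The next lemma lets us cut the plane into blocks. The one after it shows that the interior of a trap is magnetized even under free boundary conditions.

\begin{lemma}\label{lem:local}
Let $x\in B\subseteq I$, where $B$ and $I$ are intervals with $I\cap[x-r,x+r]\subseteq B$. Then, for $H\ge0$, $y\in I$ and $t\in\Z$,
\[
0\le\av{\sigma_{x,0}}_{I,H}-\av{\sigma_{x,0}}_{B,H}\le m_r(x),\qquad
0\le\av{\sigma_{x,0}\sigma_{y,t}}_I-\av{\sigma_{x,0}\sigma_{y,t}}_B\le m_r(x).
\]
The last correlation is read as zero if $y\notin B$.
\end{lemma}

\begin{lemma}\label{lem:screen}
For $I=[1,n]$ and $x\in I$, let
$\Theta(x)=\min\big\{\min_{[x,n]}S-S_1,\ S_n-\max_{[1,x]}S\big\}$. Then, for $t\ge1$,
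\[
\av{\sigma_{x,0}\sigma_{x,t}}_I\ \ge\ \big(1-Ct\sqrt n\,e^{-\Theta(x)}\big)\,m_I^{++}(x)^2 .
\]
\end{lemma}

\subsection{Correction factors at the two ends of a trap}\label{sec:corr}

If $S$ climbs steeply from $x$ to $y$, then the large entries of $G_I$ lie near the position $(x,y)$, and they form a block of rank one. The lifetime is then $e^{\Delta(x,y)}/2$ times two correction factors, one determined near each end. To record this, set
\[
U_k(x)=\sum_{|x'-x|\le k}a_{x'}^2e^{-2(S_{x'}-S_x)},\qquad
V_k(y)=\sum_{|y'-y|\le k}b_{y'}^2e^{2(S_{y'+1}-S_{y+1})} .
\]
For $y-x>2k$, define the \emph{local weight} and the \emph{share} of the pair $(x,y)$ by
\[
W(x,y)=\sum_{|x'-x|\le k,\ |y'-y|\le k}g_{x'y'}^2=e^{2\Delta(x,y)}U_k(x)V_k(y),\qquad
\omega(x,y)=\frac{g_{xy}^2}{W(x,y)}\le1 .
\]
The \emph{middle} of the pair is the word of couplings indexed by $[x+k+1,y-k-1]$. The shares of the pairs belonging to one trap will sum to nearly one, so a sum of shares counts traps.

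Under $\P^+$, the columns are independent, with law $\tilde\nu$ for $x\ge0$ and law $\nu$ for $x<0$. Under $\P^-$, they have law $\tilde\nu$ for $x\le0$ and law $\nu$ for $x>0$. Define
\begin{equation}\label{eq:xi}
\xi=\frac{d_1d_2}{2^\gamma\,\gamma v},\qquad
d_1=\E^+\big[a_0^2\,U_\infty(0)^{\gamma/2-1}\big],\qquad
d_2=\E^-\big[b_0^2\,V_\infty(0)^{\gamma/2-1}\big].
\end{equation}

\begin{prop}\label{prop:count}
We have $\xi\in(0,\infty)$. If $s\to\infty$, $k=\lceil\sqrt s\,\rceil$ and $s'=s+O(1)$, then
\begin{equation}\label{eq:count}
\sum_{y>2k}\E\big[\omega(0,y);\ W(0,y)>4e^{2s'}\big]\sim\xi e^{-\gamma s'} .
\end{equation}
Let $\mathcal T$ be a measurable set of finite words such that, $\tP$-almost surely, the word indexed by $[0,n-1]$ lies in $\mathcal T$ for all large $n$. If each expectation in (\ref{eq:count}) is restricted to the event that the middle of $(0,y)$ is not in $\mathcal T$, then the sum is $o(e^{-\gamma s})$.
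\end{prop}

\subsection{The form of the constants in Theorem \ref{thm:main}}

Each factor in the amplitudes comes from one part of the trap. The renewal theorem, applied to the middle, supplies $1/(\gamma v)$. The foot and the top of the ascent supply $d_1$ and $d_2$.

Inside a long trap the couplings follow the tilted law, under which the model is ordered. A trap of lifetime $e^s$ has about $s/v$ columns, and each carries the spontaneous magnetization of the tilted model. This accounts for $\rho_1$ and $\rho_2$, and for the logarithms in Theorem \ref{thm:main}.

\subsection{A comparison with the approach for walks on trees}

The plan of the proof is taken from Hammond \cite{Ham}, who builds on Ben Arous and Hammond \cite{BH}. There, the strength of a trap is written as a product of many independent biases, times correction factors that are nearly determined close to the ends of the trap. A non-lattice condition and the renewal theorem give a pure power tail, and the limit law follows by comparison with independent traps.

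The squared Hilbert--Schmidt norm of $G_I$ has the same form as the mean crossing time of a one-dimensional walk in random environment. Thus (\ref{eq:tail}) and the first half of Theorem \ref{thm:main}(iv) are close relatives of results in \cite{KKS,ESZ}; the analogy was noted in \cite{IR}. Counting by shares is in the spirit of Siegmund and Yakir \cite{SY}. The diagonalization of $T_I$ is Kaufman's \cite{Kau,SML}. The conserved operator behind Proposition \ref{prop:bc} is the zero mode that Peschel \cite{Pes} used to compute boundary magnetizations.

Two difficulties have no counterpart for walks. First, a trap has a magnetic moment, which the eigenvalues do not determine. We identify it with Lemmas \ref{lem:local} and \ref{lem:screen}. Second, when $\gamma>1$ the deep traps are not the leading contribution to $M(H)$. We remove the regular terms by taking finite differences of high order, and we recover the expansion from the positivity in (\ref{eq:LY}).

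\subsection{Related models}

Hypothesis \ref{hyp:nonlat} is used only once, in (\ref{eq:renewal}). Without it, one expects the amplitudes to become log-periodic functions. We also expect the method to apply to the random transverse-field Ising chain. Neither extension is proved here, and we do not treat the ordered side of the transition.

\section{The path to Theorem \ref{thm:trap}}\label{sec:trap}

\subsection{Proof of Proposition \ref{prop:spec}}

We use Kaufman's theorem \cite{Kau,SML} in the following form. Take $2n$ anticommuting Hermitian involutions on $\mathbb C^{2^n}$, and let $T$ be a positive definite operator such that $O\mapsto TOT^{-1}$ preserves their span. Then this map has eigenvalues $e^{\pm\varepsilon_1},\dots,e^{\pm\varepsilon_n}$ on the span, with $\varepsilon_i\ge0$. The eigenvalues of $T$ are a common multiple of the numbers $\exp\{-\sum_{i\in J}\varepsilon_i\}$, $J\subseteq[1,n]$.

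Take $I=[1,n]$, and put $\alpha_x=R_1\cdots R_{x-1}\sigma_x$ and $\beta_x=\alpha_xR_x$. The operators $\alpha_x$ and $i\beta_x$ are anticommuting Hermitian involutions, and
\[
R_x=\alpha_x\beta_x,\qquad \sigma_x\sigma_{x+1}=\beta_x\alpha_{x+1}.
\]
In the basis $(\alpha_x,\beta_x)$, define symmetric matrices $\sL$ and $\sK$. The only non-zero entries of $\sL$ are $L_x^*$, between $\alpha_x$ and $\beta_x$. Those of $\sK$ are $K_x$, between $\beta_x$ and $\alpha_{x+1}$. By the anticommutation relations, conjugation by $e^{\mathcal L}$ acts as $e^{-2\sL}$, and conjugation by $e^{\mathcal K/2}$ acts as $e^{\sK}$. Hence conjugation by $T_I$ acts as $QQ^{\top}$, where $Q=e^{\sK}e^{-\sL}$. Set
\[
Q_-=\tfrac12\big(Q-(Q^{\top})^{-1}\big)=\sinh\sK\cosh\sL-\cosh\sK\sinh\sL .
\]
Then
\begin{equation}\label{eq:Q}
4Q_-^{\top}Q_-=Q^{\top}Q+(Q^{\top}Q)^{-1}-2,\qquad 4Q_-Q_-^{\top}=QQ^{\top}+(QQ^{\top})^{-1}-2 .
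\end{equation}
The matrix $Q_-$ exchanges the span of the $\alpha_x$ with that of the $\beta_x$. On the first span it acts by
\[
(Dp)_x=\sinh K_x\cosh L^*_{x+1}\;p_{x+1}-\cosh K_x\sinh L_x^*\;p_x,
\]
where $K_n$ is read as zero. Back substitution, with $e^{X_x}=\tanh K_x/\tanh L_x^*$, gives $D^{-1}=-G_I$.

The sign change $\beta_x\mapsto-\beta_x$ conjugates $Q^{\top}Q$ to its inverse, so it exchanges the eigenspaces for $e^{\varepsilon}$ and $e^{-\varepsilon}$. By (\ref{eq:Q}), for $\varepsilon>0$ the multiplicity of $\sinh^2(\varepsilon/2)$ in $D^{\top}D$ therefore equals that of $e^\varepsilon$ in $Q^{\top}Q$. The matrix $D^{\top}D$ is positive definite and tridiagonal, with non-zero entries next to the diagonal. Its $n$ eigenvalues are thus positive and simple. This proves the first assertion.

Now $\tau=1/\varepsilon_1$ and $\tau'=1/\varepsilon_2$. Since $\|D\|\le C$, all singular values of $G_I$ are at least $c$, and (\ref{eq:norm}) follows.

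The product of the top two singular values of $G_I$ is the norm of its matrix of $2\times2$ minors. The minor with rows $x<x'$ and columns $y<y'$ vanishes if $x'\le y$, because it then comes from a block of rank one. Otherwise it is the product of the entries at $(x,y)$ and $(x',y')$. Therefore
\[
\tau\tau'\le Cn^2\max_{x\le y<x'\le y'}e^{\Delta(x,y)+\Delta(x',y')} .
\]
The $\gamma$-th power of each exponential has mean one. Markov's inequality, a union bound and $\tau'\ge c$ give (\ref{eq:crude}).

Finally, $\av{\sigma_{x,0}\sigma_{y,t}}_I=(\sigma_x\Phi_0,T_I^{|t|}\sigma_y\Phi_0)$. The top two eigenvalues are simple, so $\Phi_0$ and $\Phi_1$ are each even or odd under the global spin flip. Hence
\begin{equation}\label{eq:parity}
(\Phi_0,\sigma_x\Phi_0)=(\Phi_1,\sigma_x\Phi_1)=0 .
\end{equation}
Expanding in eigenvectors gives (\ref{eq:spectral}) with $(\Phi_1,\sigma_x\Phi_0)(\Phi_1,\sigma_y\Phi_0)$ in place of $\psi_x\psi_y$. Correlations are non-negative, so letting $t\to\infty$ shows that this product is non-negative. We may thus choose the sign of $\Phi_1$ so that $(\Phi_1,\sigma_x\Phi_0)=\psi_x$ for all $x$, and we do so from now on. \qed

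\subsection{Proof of Proposition \ref{prop:bc}}

Let $m^{f+}(x)$ be the magnetization in $I=[1,n]$ with a free left side and a plus right side. The transfer matrix $T$ is now formed with $\mathcal K+K_n\sigma_n$ in place of $\mathcal K$. The operator $\alpha_{n+1}=R_1\cdots R_n$ is a Hermitian involution that anticommutes with every $\alpha_x$ and $\beta_x$, $x\le n$, and $\sigma_n=\beta_n\alpha_{n+1}$. The computation that led to (\ref{eq:Q}) therefore applies on the span of these $2n+1$ operators.

Let $w_1=e^{-S_1}$, and $w_x=e^{-S_x}/\cosh K_{x-1}$ for $2\le x\le n+1$. Put $\Psi=\sum_xw_x\alpha_x$. With $K_0$ read as zero, the coefficient of $\beta_x$ in $Q_-^{\top}\Psi$ is
\[
\cosh L_x^*\sinh K_x\;w_{x+1}-\sinh L_x^*\cosh K_{x-1}\;w_x=0 .
\]
By (\ref{eq:Q}), $QQ^{\top}$ fixes $\Psi$, which means that $\Psi$ commutes with $T$. Since $\Psi^2=\|w\|^2$, the unit Perron vector $\Phi$ of $T$ satisfies $\Psi\Phi=\pm\|w\|\Phi$.

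The operator $\sigma_x$ commutes with $\alpha_y$ for $y\le x$ and anticommutes with it for $y>x$. Evaluating $(\Phi,(\sigma_x\Psi+\Psi\sigma_x)\Phi)$ in two ways, we find that
\begin{equation}\label{eq:zeromode}
\|w\|\,m^{f+}(x)=\Big|\Big(\Phi,\ \sigma_x\sum_{y\le x}w_y\alpha_y\,\Phi\Big)\Big|\le\Big(\sum_{y\le x}w_y^2\Big)^{1/2},
\end{equation}
with equality for $x=1$, because $\alpha_1=\sigma_1$. So $m^{f+}(x)$ is at most the first term in (\ref{eq:plusplus}).

Reflecting the strip reverses the potential and changes its sign, up to an additive constant and a bounded error. The second term in (\ref{eq:plusplus}) thus bounds the magnetization $m^{+f}(x)$ with the two boundary conditions exchanged. The GHS inequality gives $m^{++}_I\le m^{f+}+m^{+f}$, which proves (\ref{eq:plusplus}).

It follows that $m_r(0)$ is at most $C\sqrt r$ times a sum of $2r+2$ terms $e^{\Delta(x,y)}$, each involving at least $r$ increments. Let $\vartheta=\min\{1,\gamma/2\}$. Then $\E e^{\vartheta X_0}<1$ and $m_r\le m_r^\vartheta$, so $\E m_r(0)\le Ce^{-cr}$.

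Lastly, Griffiths' inequalities and the case of equality in (\ref{eq:zeromode}) give, as $n\to\infty$,
\[
m^+(1)\ge\Big(\sum_{x\ge1}e^{-2(S_x-S_1)}\Big)^{-1/2}.
\]
This is positive $\tP$-almost surely, since $v>0$. \qed

\subsection{Proofs of Lemmas \ref{lem:local} and \ref{lem:screen}}

In both proofs we argue in finite rectangles and then pass to the limit.

\medskip
\noindent{\bf Proof of Lemma \ref{lem:local}.}
The lower bounds are Griffiths' inequalities. For the first upper bound, fix the spins in the columns of $I\setminus B$ to be plus, which can only increase the magnetization. These spins act on $B$ as a non-negative field. By GHS, the resulting magnetization is at most $\av{\sigma_{x,0}}_{B,H}$ plus the magnetization caused by that field alone. The latter is at most $m_r(x)$.

For the second upper bound, use the FK representation on $I$. The vertex $(x,0)$ is joined to a column of $I\setminus B$ with probability at most $m_r(x)$. If it is not so joined, condition on the union of the clusters that meet those columns. The remaining edges then have the free measure on a subgraph of $B\times\Z$. They join $(x,0)$ to $(y,t)$ with probability at most $\av{\sigma_{x,0}\sigma_{y,t}}_B$. \qed

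\noindent{\bf Proof of Lemma \ref{lem:screen}.}
We may assume that $x<n$, since $\Theta(n)\le0$. The dual of the free FK measure on $I$ is a wired measure for a layered model. The dual column $y+\frac12$ has vertical coupling $-\frac12\log\tanh K_y$, and it is joined to the next one by the coupling $L^*_{y+1}$. These couplings lie in a compact subset of $(0,\infty)$. The dual potential has increments $-\log\tanh K_y-2L_{y+1}$, so it equals $-S$ up to an additive constant and a bounded error.

Let $\mathcal D$ be the dual cluster of the boundary. Let $\mathcal E$ be the event that $\mathcal D$ contains none of the dual vertices $(x+\frac12,i+\frac12)$, $0\le i<t$. Applying (\ref{eq:plusplus}) to the dual model shows that, in the limit of tall rectangles, $\mathcal E$ fails with probability at most $Ct\sqrt n\,e^{-\Theta(x)}$.

If $(x,0)$ and $(x,t)$ are not connected, then an open dual circuit, possibly passing through the boundary, separates them. It crosses the vertical segment between them, so it visits one of the above dual vertices. On $\mathcal E$, this circuit is therefore disjoint from $\mathcal D$, and it surrounds one of the two points.

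Given $\mathcal D$, the dual edges disjoint from $\mathcal D$ have a free measure. They are thus dominated by the dual of the primal measure that is wired on the outer boundary of the rectangle. Under this wired measure, by FKG, both points are joined to the boundary with probability at least $m_I^{++}(x)^2$. In that case no open dual circuit surrounds either of them. Hence, on $\mathcal E$, the conditional probability given $\mathcal D$ that the two points are connected is at least $m_I^{++}(x)^2$. \qed

\subsection{Proof of Proposition \ref{prop:count}}

Let $0<p<\gamma/2$. The quantity $\E^+e^{-2pS_x}$ equals $(\E e^{(\gamma-2p)X_0})^x$ for $x\ge0$, and $(\E e^{2pX_0})^{|x|}$ for $x<0$. It decays geometrically in $|x|$, so $\E^+U_\infty(0)^p<\infty$. Also $U_k(0)\ge a_0^2\ge c$. Thus $d_1\in(0,\infty)$. By monotone or bounded convergence,
\begin{equation}\label{eq:d1}
\E\big[e^{\gamma\Delta(0,k)}a_0^2\,U_k(0)^{\gamma/2-1}\big]=\E^+\big[a_0^2\,U_k(0)^{\gamma/2-1}\big]\to d_1 .
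\end{equation}
In the same way, $\E\big[e^{\gamma\Delta(-k,0)}b_0^2\,V_k(0)^{\gamma/2-1}\big]\to d_2\in(0,\infty)$.

Put $Y_r=\sum_{n\ge0}e^{-\gamma(S_n-r)}\mathbf 1_{S_n>r}$. Under $\tP$, the walk $S$ is non-arithmetic with drift $v>0$. The key renewal theorem on the line \cite[XI.9]{Fel} says that $\tE\sum_n\varphi(S_n-r)\to v^{-1}\int\varphi$ as $r\to\infty$, for directly Riemann integrable $\varphi$. Hence
\begin{equation}\label{eq:renewal}
\sum_{n\ge0}\P(S_n>r)=e^{-\gamma r}\,\tE Y_r\sim\frac{e^{-\gamma r}}{\gamma v},\qquad r\to\infty .
\end{equation}

The couplings indexed by $[-k,k]$, by the middle of $(0,y)$, and by $[y-k,y+k]$ are independent. The law of the two end words does not depend on $y$. These end words determine $\omega(0,y)=a_0^2b_y^2/(U_k(0)V_k(y))$. The event in (\ref{eq:count}) says that the sum of the $n=y-2k-1$ increments in the middle exceeds
\[
r=s'+\log2-\Delta(0,k)-\Delta(y-k,y)-\tfrac12\log\big(U_k(0)V_k(y)\big).
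\]
The couplings are bounded, so $r=s+O(k)$ whatever the end words are. We may therefore fix these words, sum over $n$, and apply (\ref{eq:renewal}) uniformly. The left side of (\ref{eq:count}) is then $(1+o(1))(\gamma v)^{-1}\E[\omega e^{-\gamma r}]$. This expectation factorizes over the two ends, and (\ref{eq:d1}) and its analogue yield (\ref{eq:count}).

For the last assertion, note that $\sup_r\tE Y_r^2<\infty$. Indeed, under $\tP$ the number of visits of the walk to an interval of length one has an exponential tail, uniformly in the interval. Also, $S_n>r$ forces $n\ge cr$. If we restrict (\ref{eq:renewal}) to words outside $\mathcal T$, the Cauchy--Schwarz inequality bounds the sum by
\[
Ce^{-\gamma r}\;\tP\big(\text{for some $n\ge cr$, the word indexed by $[0,n-1]$ is not in }\mathcal T\big)^{1/2}=o(e^{-\gamma r}).
\]
We then average over the end words as before. \qed

\subsection{Completing the proof of Theorem \ref{thm:trap}}

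Let $k=\lceil\sqrt s\,\rceil$, $G=G_{[1,N]}$ and $\lambda=\E e^{\gamma X_0/2}<1$. Call an event \emph{negligible} if its probability is at most $Ce^{-\gamma s-ck}$. Since $N\le s^4$, powers of $N$ can be absorbed in this bound. All estimates below are uniform in $N$.

\subsubsection{Regular environments}

Fix a small $\eta>0$ and a large $C_0$. A pair $(x,y)$ in $[-N,2N]$ is \emph{deep} if $\Delta(x,y)\ge s-\eta k$. A deep pair has $y-x\ge cs$. We call the environment \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] Any two deep pairs $(x,y)$ and $(x',y')$ satisfy $|x-x'|+|y-y'|\le k$.
\item[(R2)] Every deep pair has $y-x\le C_0s$.
\item[(R3)] $\tau\tau'\le e^{s+k}$.
\item[(R4)] If $(x,y)$ is deep and $z\in[1,N]$ is at distance more than $k+1$ from $[x,y]$, then $m_k(z)\le N^{-2}$.
\end{enumerate}

\begin{lemma}\label{lem:regular}
For suitable $\eta$ and $C_0$, the event that the environment is not regular is negligible.
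\end{lemma}

\noindent{\bf Proof.}
If the symmetric difference of $[x,y]$ and $[x',y']$ has $l$ elements, then $\E e^{\gamma(\Delta(x,y)+\Delta(x',y'))/2}=\lambda^l$. Two deep pairs that violate (R1) have $l>k$. Two given pairs therefore do so with probability at most $e^{-\gamma s}(e^{\gamma\eta}\lambda)^k$, which is negligible for small $\eta$.

For (R2), use
\begin{equation}\label{eq:long}
\P\big(\Delta(x,y)\ge0\big)\le\lambda^{y-x},
\end{equation}
and choose $C_0$ with $\lambda^{C_0}\le e^{-2\gamma}$. For (R3), use (\ref{eq:crude}).

In (R4), the variables $\Delta(x,y)$ and $m_k(z)$ are independent. By Proposition \ref{prop:bc}, a given triple $(x,y,z)$ violates the condition with probability at most $CN^2e^{-\gamma s+\gamma\eta k-ck}$, which is negligible for small $\eta$. A union bound finishes each case. \qed

\subsubsection{The tail of the lifetime}

For $s'=s+O(1)$, let
\[
\cN(s')=\sum_{1\le x<y-2k,\ y\le N}\omega(x,y)\,\mathbf 1_{W(x,y)>4e^{2s'}} .
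\]
The event in the indicator forces $\Delta(x,y)\ge s-Ck\ge0$. By (\ref{eq:long}), the terms with $y>C_0s$ contribute $o(e^{-\gamma s})$ to (\ref{eq:count}). Since $N/s\to\infty$, Proposition \ref{prop:count} and stationarity give
\begin{equation}\label{eq:meanN}
\E\,\cN(s')\sim\xi Ne^{-\gamma s'} .
\end{equation}

Let $W_*$ be the sum of $g_{xy}^2$ over the deep pairs. The other pairs in $[-N,2N]$ contribute at most $CN^2e^{2s-2\eta k}=o(e^{2s})$ to $\sum g_{xy}^2$. Consider a regular environment, and a pair at distance more than $k$ from the ends of $[-N,2N]$. By (R1),
\begin{equation}\label{eq:Wstar}
W(x,y)\le W_*+o(e^{2s}),\qquad\text{and}\qquad W(x,y)\ge W_*\ \text{ if $(x,y)$ is deep.}
\end{equation}
In particular, $\cN(s')\le1+o(1)$ in regular environments. In all environments, $\cN(s')\le N^2$.

The operator norm is at most the Hilbert--Schmidt norm, so $\|G\|^2\le CW_*+o(e^{2s})$. We may therefore fix $c_1>0$ such that, for large $s$, the inequality $W_*\le c_1e^{2s}$ implies that $\tau\le e^s$ and $\cN(s-1)=0$.

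Let $\mathcal B$ be the event that at least one of the following occurs:
\begin{itemize}
\item the environment is not regular;
\item $W_*>c_1e^{2s}$, and some deep pair has an endpoint within distance $k$ of $1$ or $N$.
\end{itemize}
Suppose that the second occurs in a regular environment. Then every deep pair has an endpoint within $2k$ of $1$ or $N$. By (R2) and (\ref{eq:Wstar}), each has local weight above $c_1e^{2s}$, and their shares sum to $1-o(1)$. By Proposition \ref{prop:count} and stationarity, the pairs with one prescribed endpoint and local weight above $c_1e^{2s}$ have expected total share $O(e^{-\gamma s})$. Markov's inequality and Lemma \ref{lem:regular} now give
\begin{equation}\label{eq:B}
\P(\mathcal B)+\E[\cN(s');\mathcal B]\le Cke^{-\gamma s}=o(Ne^{-\gamma s}).
\end{equation}

Next, suppose that $\mathcal B$ does not occur, and that $\tau>e^s$ or $\cN(s-1)>0$. Then $W_*>c_1e^{2s}$, and some deep pair lies in $[1-k,N+k]$. By (R1) and the definition of $\mathcal B$, all deep pairs lie in $[k+2,N-k-1]$.

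For a deep pair $(x,y)$, the submatrix of $G$ with rows $[x-k,x+k]$ and columns $[y-k,y+k]$ has rank one. Its squared norm is $W(x,y)$. Hence
\[
W_*\le W(x,y)\le\|G\|^2\le W_*+o(e^{2s}).
\]
By (\ref{eq:norm}), it follows that
\begin{equation}\label{eq:shares}
4\tau^2=(1+o(1))W_*,\qquad \sum_{(x,y)\ \mathrm{deep}}\omega(x,y)=1-o(1).
\end{equation}
Fix $\delta\in(0,1)$. By (\ref{eq:Wstar}) and (\ref{eq:shares}), for large $s$ and outside $\mathcal B$,
\[
(1-\delta)\,\cN(s+\delta)\le\mathbf 1_{\tau>e^s}\le(1+\delta)\,\cN(s-\delta).
\]
Take expectations, use (\ref{eq:meanN}) and (\ref{eq:B}), and let $\delta\to0$. This proves (\ref{eq:tail}).

\subsubsection{The magnetic moment}

Suppose that the environment is regular and that $\tau>e^s$. Then $[1,N]$ contains a deep pair; let $(x,y)$ be any such pair. By (R3) and (\ref{eq:norm}), we have $\tau'\le e^k$ and $\Delta(x,y)=s+O(k)$.

Every interval with at most $2k+1$ elements has lifetime at most $e^{Ck}$. Take $t=\lceil e^{C_1k}\rceil$, with $C_1$ so large that $te^{-k}$ exceeds both this bound and $\tau'$. By (\ref{eq:spectral}),
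\begin{equation}\label{eq:psi}
\psi_z^2=\av{\sigma_{z,0}\sigma_{z,t}}_{[1,N]}+O(e^{-s/2})\qquad\text{for all }z\in[1,N].
\end{equation}

Let $z$ be at distance more than $k+1$ from $[x,y]$. Apply Lemma \ref{lem:local} with $B=[z-k,z+k]\cap[1,N]$, and then (R4) and (\ref{eq:spectral}). This gives $\psi_z^2\le N^{-2}+O(e^{-s/2})$. Since $\psi_z\le1$ for all $z$, we conclude that
\begin{equation}\label{eq:middle}
\mu_j=\sum_{z=x+k+1}^{y-k-1}\psi_z^{\,j}+O(k).
\end{equation}
By (R2), $\mu_j\le Cs$. In environments that are not regular we still have $\mu_j\le N$, and these have conditional probability at most $Ce^{-ck}$ given $\tau>e^s$. For (\ref{eq:moment}), it is thus enough to show that $\mu_j/s\to\rho_j$ in conditional probability.

Fix $\zeta\in(0,v/10)$. Let $m_r^\square(z)$ be the magnetization at the centre of the box $[z-r,z+r]\times[-r,r]$ with plus spins outside it. It decreases to $m^+(z)$ as $r\to\infty$. We may therefore fix $r$ with $\tE[m_r^\square(0)^j]<v\rho_j+\zeta$ for $j=1,2$. Let $\mathcal T$ consist of the words, indexed by $[0,n-1]$, such that, for $j=1,2$,
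\begin{gather*}
\max_{0\le i\le n}|S_i-vi|\le\zeta n,\\
\sum_{r<z<n-r}m_r^\square(z)^j\le n(v\rho_j+\zeta),\qquad
\sum_{0<z<n}m^{++}_{[1,n-1]}(z)^j\ge n(v\rho_j-\zeta).
\end{gather*}
Each quantity here depends only on the word. The strong law, the ergodic theorem and the inequality $m_I^{++}\ge m^+$ show that $\mathcal T$ satisfies the condition of Proposition \ref{prop:count}.

Suppose that $\tau>e^s$, that $\mathcal B$ does not occur, and that no deep pair has its middle in $\mathcal T$. By (\ref{eq:Wstar}) and (\ref{eq:shares}), the pairs with middle outside $\mathcal T$ then contribute at least $1/2$ to $\cN(s-1)$. By Proposition \ref{prop:count}, this has probability $o(Ne^{-\gamma s})$. With conditional probability tending to one, we may therefore choose the deep pair $(x,y)$ with its middle in $\mathcal T$.

Relabel this middle as $[0,n-1]$. Then $S_n=s+O(k)$, so $|vn-s|\le\zeta n+Ck$.

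For an upper bound on $\psi_z$, fix all spins outside the two boxes of radius $r$ about $(z,0)$ and $(z,t)$ to be plus. By (\ref{eq:psi}), $\psi_z\le m_r^\square(z)+o(1)$ for $r<z<n-r$.

For a lower bound, delete the columns outside $[1,n-1]$ and apply Lemma \ref{lem:screen}. If $z$ is at distance at least $3\zeta n/v$ from both ends of this interval, then $\Theta(z)\ge\zeta n$. Since $n\ge cs$ and $\log t=O(\sqrt s)$, we obtain $\psi_z\ge m^{++}_{[1,n-1]}(z)-o(1)$ for these $z$.

Summing the two bounds in (\ref{eq:middle}) gives $|\mu_j-s\rho_j|\le C\zeta s+o(s)$, with $C$ independent of $\zeta$. As $\zeta$ is arbitrary, Theorem \ref{thm:trap} is proved. \qed

\section{Comparison with independent blocks}\label{sec:blocks}

To study traps of lifetime about $e^s$, we cut the plane into blocks whose width is a power of $s$. Such a block is much wider than the trap, and it rarely holds more than one. There are two preparatory steps.

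\medskip
\noindent{\bf Step 1: averaging over one block.} Theorem \ref{thm:trap} extends to functions that decay fast enough on shallow traps.

\begin{lemma}\label{lem:average}
Let $j\in\{1,2\}$. Let $\varphi$ be continuous on $(0,\infty)\times[0,\infty)$, and suppose that $|\varphi(w,\mu)|\le C(1+\mu)^C\min\{1,w^p\}$ for some $p>\gamma$. For the interval $[1,N]$, uniformly in $s^2\le N\le s^3$ as $s\to\infty$,
\[
\E\,\varphi(\tau e^{-s},\mu_j/s)=Ne^{-\gamma s}\Big(\xi\int_0^\infty\varphi(w,\rho_j)\,\gamma w^{-\gamma-1}dw+o(1)\Big).
\]
\end{lemma}

\noindent{\bf Step 2: replacing a block by a two-state system.} Let $\Sigma=\sum_{x\in I}\sigma_x$. Let $F_I(H)$ be the logarithm of the top eigenvalue of $T(H)=e^{H\Sigma/2}T_Ie^{H\Sigma/2}$. Then $F_I$ is even, $F_I(0)=0$, and $F_I'(H)=\sum_{x\in I}\av{\sigma_{x,0}}_{I,H}$ for $H\ge0$. In particular, $|F_I(H)|\le|I|\,|H|$.

\begin{lemma}\label{lem:twolevel}
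Let $|I|=n\ge2$. The function $F_I$ extends analytically to the disc $|H|\le c/(n\tau)$, where it is bounded by $C/\tau$. For real $H$, in the notation of (\ref{eq:twolevel}),
\[
\big|F_I(H)-E_{\tau,\mu_1}(H)\big|\le C\tau'\big(\tau^{-1}+n|H|\big)^2 .
\]
\end{lemma}

\subsection{Proofs for steps 1 and 2}

\noindent{\bf Proof of Lemma \ref{lem:average}.}
Let $k=\lceil\sqrt s\,\rceil$. By (\ref{eq:crude}),
\begin{equation}\label{eq:shallow}
\E\big[(\tau e^{-s})^p;\ \tau\le e^{s-k}\big]\le CN^Ce^{-\gamma s-(p-\gamma)k}.
\end{equation}
Since $\mu_j\le N$, the event $\tau\le e^{s-k}$ contributes $o(Ne^{-\gamma s})$.

For $0\le i<k$, apply Theorem \ref{thm:trap} at the level $s-i-1$. It shows that the event $e^{s-i-1}<\tau\le e^{s-i}$ contributes at most $CNe^{-\gamma s}e^{-(p-\gamma)i}$. The sum of these bounds over $i\ge i_0$ is an arbitrarily small multiple of $Ne^{-\gamma s}$ when $i_0$ is large.

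For fixed $i_0$, Theorem \ref{thm:trap} shows that the law of $(\tau e^{-s},\mu_j/s)$, restricted to $\tau>e^{s-i_0}$ and divided by $Ne^{-\gamma s}$, converges weakly to
\[
\xi\gamma w^{-\gamma-1}\mathbf 1_{w>e^{-i_0}}\,dw\otimes\delta_{\rho_j}.
\]
Uniform integrability is provided by (\ref{eq:moment}). Let $s\to\infty$ and then $i_0\to\infty$. \qed

\noindent{\bf Proof of Lemma \ref{lem:twolevel}.}
The symmetric matrix $T_I$ has spectral gap $1-e^{-1/\tau}$, which is comparable to $1/\tau$. On the stated disc, for small $c$, the norm $\|T(H)-T_I\|\le Cn|H|$ is at most a quarter of this gap. By analytic perturbation theory \cite[Chapter II]{Kato}, $T(H)$ has exactly one eigenvalue within a quarter of the gap from $1$, and this eigenvalue is analytic in $H$. This gives the first assertion.

Put $\delta=\tau^{-1}+n|H|$. Both $F_I$ and $E_{\tau,\mu_1}$ are bounded by $n|H|$, so we may assume that $\delta\tau'$, and hence $\delta$, is small.

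Let $T^0$ be obtained from $T_I$ by raising its second eigenvalue to one. Write $T(H)=T^0+Z$, so that $\|Z\|\le C\delta$. We have $T(H)=T_I+\frac H2(\Sigma T_I+T_I\Sigma)+O(\delta^2)$. By (\ref{eq:parity}), the compression of $Z$ to the span of $\Phi_0$ and $\Phi_1$ is
\[
\begin{pmatrix}0&\mu_1H\\ \mu_1H&-1/\tau\end{pmatrix}+O(\delta^2).
\]
Its top eigenvalue is $z_*=E_{\tau,\mu_1}(H)+O(\delta^2)$. The top eigenvalue of $T(H)$ is at least $1+z_*$.

Conversely, take a unit vector whose component orthogonal to $\Phi_0$ and $\Phi_1$ has norm $y$. The quadratic form of $T(H)$ at this vector is at most
\[
1+z_*+C\delta y-cy^2/\tau'\le1+z_*+C\delta^2\tau' .
\]
Taking logarithms completes the proof. \qed

\subsection{The correlation along a column}

We prove Theorem \ref{thm:main}(iii). Write $\mathcal C(t)=\E\av{\sigma_{0,0}\sigma_{0,t}}_\Z$, and put $s=\log t$, $N=\lfloor s^3\rfloor$ and $r=\lceil s^2\rceil$. By Lemma \ref{lem:local} and Proposition \ref{prop:bc},
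\[
(N-2r)\big(\mathcal C(t)-Ce^{-cr}\big)\le\E\sum_{x=1}^N\av{\sigma_{x,0}\sigma_{x,t}}_{[1,N]}\le N\,\mathcal C(t).
\]
By (\ref{eq:spectral}), the sum is $\mu_2e^{-t/\tau}+O(Ne^{-t/\tau'})$. Since $\tau'^2\le\tau\tau'$, the bound (\ref{eq:crude}) gives
\begin{equation}\label{eq:second}
\P(\tau'>y)\le CN^Cy^{-2\gamma}.
\end{equation}
Taking $y=t^{3/4}$ shows that $\E e^{-t/\tau'}=o(t^{-\gamma})$. Now apply Lemma \ref{lem:average} with $\varphi(w,\mu)=\mu e^{-1/w}$:
\[
\E\big[\mu_2e^{-t/\tau}\big]\sim sNt^{-\gamma}\,\xi\rho_2\,\Gamma(1+\gamma).
\]
This proves (iii). \qed

\subsection{The Lee--Yang zeros and the magnetization}

We prove Theorem \ref{thm:main}(i) and (ii). Use the variable $u=\sinh^2H$, and set $f(u)=\int_0^HM$. Let $\Lambda_*$ be the image of $\Lambda$ under $\theta\mapsto\sin^2\theta$. Put
\[
\kappa=(1+\gamma)/2,\qquad \ell(u)=\tfrac12\log(1/u),
\]
and fix an integer $p>\kappa$. By (\ref{eq:LY}),
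\begin{equation}\label{eq:deriv}
f^{(p)}(u)=(-1)^{p-1}\frac{(p-1)!}{2}\int\frac{\Lambda_*(dz)}{(u+z)^p}.
\end{equation}
Fix $h\in(0,1)$. For any function of $u$, define the finite difference
\[
\nabla f(u)=\sum_{i=0}^p(-1)^{p-i}\binom pi f\big((1+ih)u\big).
\]
We also regard $F_I$ as a function of $u$. Let $u\to0$, and define $s$ by $se^s=u^{-1/2}$. Then $e^{-s}=s\sqrt u\sim\sqrt u\,\ell(u)$. Let $k=\lceil\sqrt s\,\rceil$.

\subsubsection{The finite difference in one block}

Let $I=[1,N]$ with $s^2\le N\le s^3$. Since $F_I$ is even in $H$, Lemma \ref{lem:twolevel} shows that it is analytic in $u$, and bounded by $C/\tau$, on the disc $|u|\le c(N\tau)^{-2}$. We use Cauchy's estimate when $N\tau\sqrt u$ is small, and $|F_I|\le N|H|$ otherwise. This gives
\begin{equation}\label{eq:apriori}
|\nabla F_I|\le CN\sqrt u\,\min\big\{1,(N\tau\sqrt u)^{2p-1}\big\}.
\end{equation}
The same finite difference of $u\mapsto E_{\tau,\mu_1}(\sqrt u)$ equals $e^{-s}\varphi_h(\tau e^{-s},\mu_1/s)$, where
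\[
\varphi_h(w,\mu)=\sum_{i=0}^p(-1)^{p-i}\binom pi\sqrt{(2w)^{-2}+\mu^2(1+ih)} .
\]
This function satisfies $|\varphi_h(w,\mu)|\le C\mu\min\{1,(\mu w)^{2p-1}\}$, and $2p-1>\gamma$. We claim that
\begin{equation}\label{eq:replace}
\E\big|\nabla F_I-e^{-s}\varphi_h(\tau e^{-s},\mu_1/s)\big|=o\big(e^{-(1+\gamma)s}\big).
\end{equation}
There are three cases.
\begin{itemize}
\item If $\tau\le e^{s-k}$, both terms are at most $CN^Ce^{-s}(\tau e^{-s})^{2p-1}$ in absolute value, and (\ref{eq:shallow}) applies.
\item If $\tau\tau'>e^{s+k}$, both terms are at most $CNe^{-s}$ in absolute value. This event is negligible, by (\ref{eq:crude}).
\item Otherwise, $\tau>e^{s-k}$ and $\tau'\le e^{2k}$. By Lemma \ref{lem:twolevel} and $H=\sqrt u+O(u^{3/2})$, the difference is at most $CN^2e^{-2s+4k}$. This case has probability at most $CN^Ce^{-\gamma(s-k)}$.
\end{itemize}
This proves (\ref{eq:replace}). Lemma \ref{lem:average} now yields
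\begin{equation}\label{eq:block}
\E\nabla F_{[1,N]}=Ne^{-(1+\gamma)s}\big(\xi\,\mathcal I_h+o(1)\big),\qquad
\mathcal I_h=\int_0^\infty\varphi_h(w,\rho_1)\,\gamma w^{-\gamma-1}dw .
\end{equation}

\subsubsection{Passing to the plane}

The boundary terms of a block may be far larger than the singularity. We cancel them by comparing two block lengths. Let $r=\lceil s^2\rceil$ and $N=2r$. Use Lemma \ref{lem:local} to compare the magnetization at $x$ in $[1,2N]$ with
\begin{itemize}
\item that in $[1,N]$, if $x\le r$;
\item that in $[N+1,2N]$, if $x>3r$;
\item that in $\Z$, for the remaining $N$ columns.
\end{itemize}
By stationarity and Proposition \ref{prop:bc}, uniformly in $H\ge0$,
\[
\big|\E F'_{[1,2N]}(H)-\E F'_{[1,N]}(H)-NM(H)\big|\le CNe^{-cr}.
\]
Integrate in $H$, apply $\nabla$, and use (\ref{eq:block}) for both lengths. We obtain
\begin{equation}\label{eq:plane}
\nabla f(u)=u^\kappa\ell(u)^{1+\gamma}\big(\xi\,\mathcal I_h+o(1)\big).
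\end{equation}
By (\ref{eq:deriv}), $f^{(p)}$ has constant sign and decreasing modulus. The mean value theorem for finite differences then gives
\begin{equation}\label{eq:sandwich}
\big|f^{(p)}\big((1+ph)u\big)\big|\le(hu)^{-p}|\nabla f(u)|\le|f^{(p)}(u)| .
\end{equation}
As $h\to0$, dominated convergence and the substitution $y=1/(2\rho_1w)$ show that
\begin{align*}
h^{-p}|\mathcal I_h|&\to\frac{\Gamma(p-\frac12)}{2\sqrt\pi}\,\rho_1(2\rho_1)^\gamma\int_0^\infty\gamma y^{\gamma-1}(1+y^2)^{\frac12-p}\,dy\\
&=\frac{(2\rho_1)^{1+\gamma}\,\Gamma(1+\gamma/2)\,\Gamma(p-\kappa)}{4\sqrt\pi}.
\end{align*}
Combine (\ref{eq:deriv}), (\ref{eq:plane}) and (\ref{eq:sandwich}), letting $u\to0$ and then $h\to0$. The result is
\begin{equation}\label{eq:stieltjes}
\int\frac{\Lambda_*(dz)}{(u+z)^p}\sim A\,\frac{\Gamma(\kappa+1)\Gamma(p-\kappa)}{\Gamma(p)}\,u^{\kappa-p}\ell(u)^{1+\gamma}.
\end{equation}

\subsubsection{Extracting the expansion}

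Here $0<\kappa<p$, and $\ell^{1+\gamma}$ is slowly varying. Karamata's Tauberian theorem for Stieltjes transforms then says that (\ref{eq:stieltjes}) is equivalent to
\begin{equation}\label{eq:zeros}
\Lambda_*[0,z]\sim Az^\kappa\ell(z)^{1+\gamma},\qquad z\downarrow0 .
\end{equation}
See \cite[Theorem 1.7.4]{BGT}; the statement at zero follows from the one at infinity by the substitution $z\mapsto1/z$ and an integration by parts. This proves (i).

Let $j=\lceil\kappa\rceil-1$, which is the number of odd positive integers below $\gamma$. By (\ref{eq:LY}),
\[
\frac{M(H)}{\sinh H\cosh H}=\sum_{i=0}^{j-1}(-u)^i\int\frac{\Lambda_*(dz)}{z^{i+1}}+(-u)^j\int\frac{\Lambda_*(dz)}{z^j(u+z)} .
\]
The integrals in the sum are finite, because $j<\kappa$. The sum thus contributes an odd analytic function of $H$ to $M(H)$. Its Taylor coefficients of order below $\gamma$ are the coefficients in (ii), and its remaining terms are $O(H^\gamma)$.

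To evaluate the last integral, integrate by parts and use (\ref{eq:zeros}). If $\kappa$ is not an integer, the integral is asymptotic to
\[
A\kappa\,\ell(u)^{1+\gamma}\int_0^\infty\frac{z^{\kappa-j-1}}{u+z}\,dz=\frac{\pi A\kappa}{\sin\pi(\kappa-j)}\,u^{\kappa-j-1}\ell(u)^{1+\gamma}.
\]
If $\kappa=j+1$, it is asymptotic to
\[
A\kappa\int_u^1\ell(z)^{1+\gamma}\,\frac{dz}z=\frac{2A\kappa}{2+\gamma}\,\ell(u)^{2+\gamma}.
\]
Finally, $u\sim H^2$, $\ell(u)\sim|\log H|$ and $(-1)^j\sin\pi(\kappa-j)=\cos(\pi\gamma/2)$. This proves (ii). \qed

\subsection{The limit laws for a wide strip}

It remains to prove Theorem \ref{thm:main}(iv). Put $s=\gamma^{-1}\log n$ and $r=\lceil s^2\rceil$. Partition $[1,n]$ into intervals $B_i$ with lengths in $[s^3/2,s^3]$. Let $e_i$ be the right endpoint of $B_i$, and set $B_i'=[e_i-2r+1,e_i+2r]$. The intervals $B_i'$ are disjoint, and their total length is $o(n)$.

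Since $e^{\gamma s}=n$, independence and (\ref{eq:tail}) give, for each $w>0$,
\begin{equation}\label{eq:max}
\P\big(\max_i\tau_{B_i}\le we^s\big)\to e^{-\xi w^{-\gamma}},\qquad \P\big(\max_i\tau_{B_i'}\le we^s\big)\to1 .
\end{equation}
The entry at $(x,y)$ of $G_{[1,n]}-\bigoplus_iG_{B_i}$ has modulus at most $Cg_{xy}$, and it vanishes unless $[x,y]$ contains some $e_i$. If $[x,y]$ contains $e_i$ and $y-x<r$, then $x,y\in B_i'$. The probability that some pair in $[1,n]$ with $y-x\ge r$ has $e^{\Delta(x,y)}>1/n$ is at most $n^{2+\gamma/2}\lambda^r$, which tends to zero. With probability tending to one, we therefore have
\[
\Big|\,\|G_{[1,n]}\|-\max_i\|G_{B_i}\|\,\Big|\le C\max_i\|G_{B_i'}\|+C .
\]
Together with (\ref{eq:norm}) and (\ref{eq:max}), this proves the limit law for $\tau_{[1,n]}$.

Now let $\gamma<1$. For each $x\in[1,n]$, the set $[x-r,x+r]\cap[1,n]$ lies in some $B_i$ or in some $B_i'$. Lemma \ref{lem:local}, Griffiths' inequalities and (\ref{eq:spectral}) give
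\begin{equation}\label{eq:chi}
0\le\chi_{[1,n]}-\sum_i\chi_{B_i}\le\sum_i\chi_{B_i'}+n\sum_{x=1}^n\sum_{t\in\Z}\min\big\{m_r(x),\,e^{-|t|/\tau_{[1,n]}}\big\}.
\end{equation}
The last term is at most $Cn\,\tau_{[1,n]}\sum_xm_r(x)^{1/2}$. It tends to zero in probability, by Proposition \ref{prop:bc} and the limit law just proved.

For each block $B$ of either kind, summing (\ref{eq:spectral}) shows that
\[
\chi_B=2\mu_1^2\tau+O(s^6\tau').
\]
Choose $p$ with $\gamma<p<\min\{1,2\gamma\}$. By (\ref{eq:second}), $\E\,\tau'^{\,p}\le Cs^C$ in each block. Sum the error terms over all blocks and divide by $e^s$. The $p$-th moment of the result is at most $Cns^Ce^{-ps}$, which tends to zero.

For $y>0$, apply Lemma \ref{lem:average} with $\varphi(w,\mu)=1-e^{-2y\mu^2w}$. Uniformly over the blocks,
\[
\E\Big[1-\exp\Big\{-y\,\frac{2\mu_1^2\tau}{s^2e^s}\Big\}\Big]=\frac{|B|}{n}\Big(\xi\,\Gamma(1-\gamma)\,(2\rho_1^2y)^\gamma+o(1)\Big).
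\]
The $B_i'$ are independent and have total length $o(n)$, so $s^{-2}e^{-s}\sum_i\chi_{B_i'}\to0$ in probability. The $B_i$ are independent and have total length $n$, so the Laplace transform of $s^{-2}e^{-s}\sum_i\chi_{B_i}$ converges to
\[
\exp\big\{-\xi\,\Gamma(1-\gamma)(2\rho_1^2y)^\gamma\big\}.
\]
Since $s^2e^s=\gamma^{-2}n^{1/\gamma}(\log n)^2$, the stable limit follows from (\ref{eq:chi}). This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
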